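\documentclass[10pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\w}{\omega}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\renewcommand{\labelenumi}{(\roman{enumi})}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\begin{document}

\begin{center}
{\Large\bf Lagrangian links in $\R^4$ and their monodromy groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We classify all closed orientable Lagrangian surfaces in $\R^4$, with any number of components, up to Lagrangian isotopy. A complete invariant is the fundamental group of the complement, marked by the meridians and by the longitudes dual to the Maslov class. We list the marked groups that occur. It follows that two such surfaces are Lagrangian isotopic exactly when some smooth isotopy between them preserves the Maslov class. It also follows that the Lagrangian monodromy group is always the stabilizer of the Maslov class in the smooth monodromy group. We determine which smooth links of tori have Lagrangian representatives, and we give links that are smoothly but not Lagrangian isotopic.
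\end{abstract}

\section{Introduction}

Throughout, $\R^4$ carries its standard symplectic form $\w$. A \emph{Lagrangian link} is a closed, orientable, embedded Lagrangian surface $L=L_1\sqcup\dots\sqcup L_n\subset\R^4$. The normal bundle of $L_i$ is isomorphic to $T^*L_i$ and has Euler number zero, so each component is a torus.

We describe a smooth isotopy of $L$ by a compactly supported ambient isotopy $\phi_s$, $s\in[0,1]$. It is \emph{Lagrangian} if every $\phi_s(L)$ is Lagrangian; no condition is put on the flux. If $\phi_1(L)=L$, the induced automorphism of $H_1(L;\Z)$ is the \emph{monodromy} of $\phi_s$. Following Yau \cite{Y}, we write $\cS(L)$ and $\cL(L)$ for the groups of monodromies of smooth and of Lagrangian self-isotopies.

The Lagrangian knot problem \cite{EP2,PS} asks how far Lagrangian isotopy is from smooth isotopy, and Yau approached it through these groups. She proved that for a Clifford torus $\cL$ is the full stabilizer of the Maslov class $\mu$ (see also \cite{Ch,BCL}). She left open how to improve a smooth isotopy that preserves $\mu$ to a Lagrangian one. For a single torus the problem was settled by Dimitroglou Rizell, Goodman and Ivrii \cite{DGI}: all Lagrangian tori in $\R^4$ are Lagrangian isotopic.

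Several tori can be linked, and here less is known. Dimitroglou Rizell and Evans \cite{DE} proved homological unlinking theorems for monotone tori. C\^ot\'e \cite{Co} gave criteria for smooth unlinking of monotone pairs. C\^ot\'e and Dimitroglou Rizell \cite{CD} showed more generally that the linking of a pair of tori is governed by algebro-topological data. To our knowledge, neither the Lagrangian isotopy classes nor the monodromy groups of disconnected links have been determined. We determine both, for any number of components and with no assumption on areas.

Orient $L$ and put $G(L)=\pi_1(\R^4\setminus L)$. The component $L_i$ has a meridian $x_i$, and a longitude $\lambda_i$ obtained by pushing off the class Poincar\'e dual to $\mu/2$ (see Section \ref{marked}). The pair $(x_i,\lambda_i)$ is defined up to conjugation in $G(L)$. A group with such a family of pairs is a \emph{marked group}. We call it \emph{triangular} if the pairs can be ordered and conjugated so that
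\begin{equation}\label{tri}
G=\langle x_1,\dots,x_n\mid [x_1,\lambda_1],\dots,[x_n,\lambda_n]\rangle,
\qquad \lambda_i\text{ a word in }x_1,\dots,x_{i-1}.
\end{equation}
Our main result is the following.

\begin{theo}\label{main}
\begin{enumerate}
\item The marked groups of oriented Lagrangian links in $\R^4$ are exactly the triangular ones.
\item Every isomorphism between the marked groups of two oriented Lagrangian links is induced, up to an inner automorphism, by an orientation preserving Lagrangian isotopy.
\end{enumerate}
\end{theo}

Thus Lagrangian isotopy classes of oriented links correspond bijectively to isomorphism classes of triangular marked groups. Theorem \ref{moves} below describes these isomorphism classes by three elementary moves on the presentations (\ref{tri}).

Next we answer Yau's question for all links. Let $r(L)$ be the number of components with $\lambda_i=1$. Let $\Sigma(L)$ be the group of signed permutations $(\sigma,\epsilon)$ for which some automorphism of $G(L)$ takes each $(x_i,\lambda_i)$ to a conjugate of $(x_{\sigma(i)}^{\epsilon_i},\lambda_{\sigma(i)}^{\epsilon_i})$.

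\begin{theo}\label{mono}
Let $\phi_s$ be a smooth isotopy between Lagrangian links $L$ and $L'$ with $\phi_1^*\mu_{L'}=\mu_L$. Then some Lagrangian isotopy from $L$ to $L'$ induces the same map $H_1(L;\Z)\to H_1(L';\Z)$ as $\phi_s$ and, up to an inner automorphism, the same map $G(L)\to G(L')$. In particular
\[
\cL(L)=\{g\in\cS(L)\mid \mu\circ g=\mu\}.
\]
Moreover, there is an exact sequence
\[
1\to\Z^{r(L)}\to\cL(L)\to\Sigma(L)\to1 .
\]
\end{theo}

For $n=1$ this sequence describes the infinite dihedral group of \cite{Y}. In the following consequences, links are unoriented and unordered.

\begin{cor}\label{cons}
\begin{enumerate}
\item A smooth link of tori in $\R^4$ is isotopic to a Lagrangian link if and only if its components can be ordered so that each bounds an embedded solid torus disjoint from the preceding components.
\item A smooth isotopy class of $n$-component links contains at most $2^{n-1}$ Lagrangian isotopy classes.
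\item Two-component Lagrangian links are classified, up to Lagrangian isotopy and also up to smooth isotopy, by one integer $k\ge0$.
\item There are three-component Lagrangian links which are smoothly isotopic but not Lagrangian isotopic.
\item If all components of $L$ are monotone with the same constant, then $L$ is Lagrangian isotopic to a union of Clifford tori in disjoint balls.
\end{enumerate}
\end{cor}

For pairs of tori, the smooth content of (i), (iii) and (v) overlaps with \cite{Co,CD}.

The proof has a geometric half and an algebraic half. In the first we put any link in fibered position and deduce that it can be built by adding tubes around loops one at a time. The neck stretching, the index count, and the idea of inflating in order to trivialize the return map of a solid torus come from \cite{DGI}. Fibered position was obtained there for a monotone torus and was expected without monotonicity. We reach it by a straightening argument that needs no moduli spaces of planes. The tubes are those used in \cite{Y,Co}. In the second half we show, by folding in the sense of Stallings \cite{St}, that any two triangular presentations of a marked group differ by moves that have Lagrangian realizations.

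We do not claim that the Lagrangian isotopy in Theorem \ref{mono} is homotopic to the given smooth one. Nor do we treat Hamiltonian isotopy or non-orientable surfaces.

Section \ref{marked} defines marked groups and the moves, and Section \ref{tubes} builds Lagrangian models from tubes. Fibered position is established in Section \ref{fibr} and the normal form in Section \ref{normal}. Section \ref{alg} contains the group theory. The results above are proved in Section \ref{proofs}. We write $S^1=\R/2\pi\Z$.

\section{Maslov class and marked groups}\label{marked}

\head{The marked group of a link.}
Let $L$ be an oriented Lagrangian link. Its Maslov class $\mu\in H^1(L;\Z)$ takes even values and is preserved by Lagrangian isotopies. Define $\delta_i\in H_1(L_i)$ by
\[
\gamma\cdot\delta_i=\mu(\gamma)/2\qquad\text{for all }\gamma\in H_1(L_i).
\]
The boundary of a tubular neighborhood of $L_i$ is a $3$-torus. Its fundamental group contains the meridian $x_i$, which has linking number $1$ with $L_i$. Each class in $H_1(L_i)$ has a unique lift to it with linking number $0$. (By \cite{EP1} this is the Lagrangian push-off, but we will not need that.) Joining the $3$-torus to the base point gives an element $x_i\in G(L)$ and a homomorphism
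\[
\iota_i:H_1(L_i)\to G(L).
\]
They are defined up to simultaneous conjugation and depend only on the smooth oriented link. We put $\lambda_i=\iota_i(\delta_i)$. Reversing the orientation of $L_i$ inverts both $x_i$ and $\lambda_i$.

An \emph{isomorphism} of marked groups is a group isomorphism which matches the pairs bijectively, each up to conjugation. A smooth isotopy that preserves orientations and Maslov classes induces such an isomorphism. The base point will always lie outside a ball containing the supports of the isotopies under discussion.

\head{Bases and moves.}
A \emph{basis} of a marked group $G$ is an ordering of the pairs, together with a choice of a representative $(x_i,\lambda_i)$ of each, for which (\ref{tri}) holds. Let $G_{<i}$ and $G_{\le i}$ be the subgroups generated by the $x_j$ with $j<i$ and with $j\le i$. Killing the later generators defines retractions onto these subgroups, and
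\[
G_{\le i}=\langle G_{<i},x_i\mid[x_i,\lambda_i]\rangle
\]
is an HNN extension. In particular $G$ is torsion free. The following reversible \emph{moves} take bases to bases.
\begin{itemize}
\item[(M0)] Conjugate all pairs by the same element of $G$.
\item[(M1)] Conjugate one pair $(x_i,\lambda_i)$ by an element of $G_{<i}$.
\item[(M2)] Exchange two consecutive indices $i<j$, provided that $\lambda_j\in G_{<i}$.
\end{itemize}
Note that (M1) changes none of the subgroups $G_{<j}$.

\section{Loops in $\R^4$ and their tubes}\label{tubes}

\head{Standard solid tori.}
Give $S^1\times\R\times\C$ coordinates $(\theta,\tau,w)$ and the form $d\tau\wedge d\theta+\w_\C$. A \emph{chart} along an oriented loop $C\subset\R^4$ is a symplectic embedding $\chi$ of a neighborhood of $S^1\times\{0\}\times\{0\}$ which maps this circle onto $C$, preserving orientation. By the isotropic neighborhood theorem \cite{MS}, charts exist and can be continued along any isotopy of loops.

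If $\chi$ is defined near $V_r=\{\tau=0,\ |w|\le r\}$, we call $V=\chi(V_r)$ a \emph{standard solid torus} with core $C$. Its boundary is Lagrangian. The class $\beta\in H_1(\partial V)$ of the positively oriented circle $|w|=r$ has $\mu(\beta)=2$. We match the orientations of $\partial V$ and $C$ by requiring $\beta\cdot\ell=1$ for a curve $\ell\subset\partial V$ parallel to $C$. Either orientation can occur, since $(\theta,\tau)$ may be replaced by $(-\theta,-\tau)$. Decreasing $r$ is called \emph{shrinking} $V$; it is a Lagrangian isotopy of $\partial V$ inside $V$.

\begin{lem}\label{chart}
Let $V,V'$ be standard solid tori with the same oriented core $C$. After shrinking, they are isotopic in any given neighborhood of $C$ through solid tori with Lagrangian boundary. The isotopy takes $\beta$ to $\beta'$.
\end{lem}

\begin{proof}
Cotangent lifts of diffeomorphisms of $S^1$ preserve $V_r$. So we may assume that the transition map between the two charts fixes the core pointwise. Conjugate it by $(\theta,\tau,w)\mapsto(\theta,s^2\tau,sw)$ and let $s\to0$. This deforms it, through germs of symplectomorphisms, to a map
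\[
(\theta,\tau,w)\mapsto(\theta,\ \tau+Q_\theta(w),\ A_\theta w).
\]
Here $A_\theta$ is a loop in $Sp(2,\R)$ and the quadratic forms $Q_\theta$ are determined by it. Deforming this loop to $e^{ik\theta}$ gives the map $(\theta,\tau-k|w|^2/2,e^{ik\theta}w)$. The image of $V_r$ under this map is joined to $V_r$ by the solid tori $\{\tau=-tk|w|^2/2,\ |w|\le r\}$, $t\in[0,1]$, whose boundaries are Lagrangian.
\end{proof}

\head{Adding a component.}
Let $K$ be a link, possibly empty, and let $V\subset\R^4\setminus K$ be an embedded solid torus with oriented boundary and core. A \emph{tail} of $V$ is a path in $\R^4\setminus K$ from the base point to the core. With a tail, the core defines an element $\lambda\in G(K)$.

Choose a neighborhood $N\cong S^1\times B^3$ of $V$, disjoint from $K$, in which $V$ is the product of $S^1$ with a flat disc. By general position, removing $N$ does not change $G(K)$. Also $\pi_1(N\setminus\partial V)\cong\Z^2$ is generated by the meridian $x$ of $\partial V$ and by $\pi_1(\partial N)\cong\Z$. Van Kampen's theorem gives
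\begin{equation}\label{vk}
G(K\cup\partial V)=\langle G(K),x\mid[x,\lambda]\rangle .
\end{equation}
This presentation contains $G(K)$ as a subgroup, and the inclusion respects the peripheral data of the components of $K$. Changing the tail conjugates $(x,\lambda)$ by an arbitrary element of $G(K)$.

Curves pushed from $\partial V$ into the interior of $V$ have linking number zero with $\partial V$. Hence $\iota(\beta)=1$ and $\iota(\ell)=\lambda$. If $V$ is standard, then $\beta\cdot\delta=1$, so $\delta\in\ell+\Z\beta$. In that case $(x,\lambda)$ is the marked pair of the new component.

\begin{lem}\label{extend}
Let $K_s$ be a Lagrangian isotopy of links, inducing $\psi:G(K_0)\to G(K_1)$. Let $V\subset\R^4\setminus K_0$ and $V'\subset\R^4\setminus K_1$ be standard solid tori with tails, such that $\psi(\lambda)=\lambda'$. After inserting stationary intervals, $K_s$ extends to a Lagrangian isotopy from $K_0\cup\partial V$ to $K_1\cup\partial V'$. The extension preserves the orientation of the new component, takes $\beta$ to $\beta'$, and induces the extension of $\psi$ with $x\mapsto x'$.
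\end{lem}

\begin{proof}
Carry the core and the tail of $V$ along an ambient isotopy extending $K_s$. Since $\psi(\lambda)=\lambda'$, the resulting loop is homotopic in $\R^4\setminus K_1$ to the core of $V'$, by a homotopy that takes tail to tail up to homotopy. A generic homotopy of loops in a $4$-manifold is an isotopy. We thus have an isotopy from one core to the other which avoids the moving link.

Continue the chart of $V$ along this isotopy. If $V$ is first shrunk enough, we obtain a family of standard solid tori which avoids the moving link. Finish with Lemma \ref{chart} and the reverse of a shrinking of $V'$. At each time we have a solid torus with a tail in the complement of the other components. So (\ref{vk}) holds throughout, and this identifies the induced isomorphism.
\end{proof}

\begin{defn}
A \emph{frame} of an oriented Lagrangian link $L$ consists of an ordering of its components and, for each $i$, a standard solid torus $V_i$ with a tail in the complement of $L_1\cup\dots\cup L_{i-1}$, such that $\partial V_i=L_i$.
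\end{defn}

Later components may pass through $V_i$. By (\ref{vk}), a frame determines a basis of $G(L)$. Given a basis $b$ of a marked group $G$, a \emph{model} of $b$ is a framed link $M$ with an isomorphism $G(M)\to G$ that takes the basis of the frame to $b$. Models exist: add thin standard solid tori successively, along loops that represent $\lambda_1,\lambda_2,\dots$.

\begin{prop}\label{models}
Suppose that two bases of $G$ are related by a sequence of moves. Then any model of the first is joined to any model of the second by an orientation preserving Lagrangian isotopy, which respects the identifications with $G$ up to an inner automorphism.
\end{prop}

\begin{proof}
For two models of the same basis, apply Lemma \ref{extend} to one component after another. It then suffices to find, for each move, a single link that serves as a model both before and after the move.

For (M0), compose the identification with an inner automorphism. For (M1), change the tail of $V_i$. For (M2), we have $\lambda_j\in G_{<i}$, so the model can be built with $V_i$, $V_j$ and their tails disjoint from each other. The two solid tori may then be added in either order, and (\ref{vk}) yields the same pairs.
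\end{proof}

\section{Fibered position of a Lagrangian link}\label{fibr}

Let $X=S^2\times S^2$ carry the split form $\w$ for which both factors have area $A$. Put $F_\infty=\{\infty\}\times S^2$ and $S_\infty=S^2\times\{\infty\}$. The complement of $F_\infty\cup S_\infty$ is a polydisc $P\subset\R^4$. We choose $A$ so large that $L\subset P$.

By a \emph{symplectic fibration} we mean a smooth $S^2$-bundle $\pi:X\to S^2$ with symplectic fibers, which agrees with the first projection near $F_\infty$ and on $S_\infty$. The link $L$ is \emph{fibered} by $\pi$ if each $\pi|_{L_i}$ is a circle bundle $L_i\to S^1$ followed by an immersion $S^1\to S^2$. The fibers of the bundles $L_i\to S^1$ are the \emph{circles of $L$}.

\begin{prop}\label{fibered}
Every Lagrangian link $L\subset P$ is fibered by some symplectic fibration. The circles of $L$ can be taken to have Maslov index $\pm2$ in $\R^4$.
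\end{prop}

\head{Neck stretching.}
We use the setup of \cite[Sections 2--4]{DGI}. Choose flat metrics on the $L_i$, scaled so that there are disjoint Weinstein neighborhoods $U_i=\{|p|\le4\}\subset T^*L_i$ in $P$. In orthonormal flat coordinates, $\w=\sum dp_k\wedge d\theta_k$. Define $J$ on $T^*L_i$ by
\[
J\partial_{\theta_k}=-\rho(|p|)\,\partial_{p_k},
\]
where $\rho>0$, $\rho(t)=1$ for $t\le1$, and $\rho(t)=t$ for $t\ge2$. This $J$ is compatible with $\w$ and is cylindrical on $\{|p|\ge2\}$.

For a primitive class $\gamma\in H_1(L_i)$, let $\theta^\perp,p^\perp$ be the coordinates orthogonal to $\gamma$. Their common level sets are $J$-holomorphic cylinders which foliate $T^*L_i$. We call them the \emph{straight cylinders} of class $\pm\gamma$.

Extend $J$ to a compatible structure on $X$, standard near $F_\infty\cup S_\infty$ and generic in the remaining region. Stretching the neck along the hypersurfaces $|p|=3$ gives compatible structures $J_N$ on $X$, equal to $J$ on $\{|p|\le2\}$, and a limit $J_\infty$ on $X\setminus L$. We need three known facts.

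\begin{itemize}
\item[(A)] The $J_N$-spheres in the class $[F_\infty]$ are the fibers of a smooth fibration \cite{Gro}. Parametrizing them by their intersections with $S_\infty$, we get a symplectic fibration $\pi_N$.
\item[(B)] A sequence of such spheres with $N\to\infty$ has a subsequence converging to a holomorphic building of genus zero \cite{BEHWZ,CM}. Its components are punctured spheres, arranged in a tree. The \emph{top} components lie in $X\setminus L$. The \emph{lower} ones lie in $T^*L$ or in the symplectization of its unit sphere bundle. Punctures are asymptotic to lifts of closed geodesics, and convergence is smooth away from punctures and nodes.
\item[(C)] A sphere $u$ in $X\setminus L$ with $k\ge1$ punctures has index
\[
\ind(u)=k-2+\mu(u),
\]
where $\mu(u)$ is the Maslov index of its compactification to a surface with boundary on $L$. For generic $J_\infty$, simple curves have $\ind\ge0$. See \cite[Section 3]{DGI}.
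\end{itemize}
In (C) one uses that no punctured curve in $X\setminus L$ stays inside some $U_i$, so that each enters the region where $J_\infty$ is generic.

\begin{lem}\label{limit}
In a building as in (B), every component in $T^*L_i$ is a simply covered straight cylinder, whose class $\gamma$ satisfies $\mu(\gamma)=\pm2$.
\end{lem}

\begin{proof}
The building has no nodes. Otherwise it would split into two closed parts of positive area, whereas its total area $A$ is the least positive period of $\w$. Suppose that it has a component in $T^*L_i$. Then all its components have punctures. No closed geodesic is contractible, so every lower component has at least two punctures. Hence the leaves of the tree are planes in $X\setminus L$, and there are at least two of them.

If $u$ is a $d$-fold cover of a simple curve $v$ with $b$ branch points, the Riemann--Hurwitz formula gives $\ind(u)=d\ind(v)+b$. So every top component has $\ind\ge0$. Planes have odd index, hence $\ind\ge1$. The Euler characteristics $2-k$ of all components add up to $2$, and the Maslov indices of the top components add up to $2c_1[F_\infty]=4$. Therefore
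\[
2\le\sum_{\rm top}\ind(u)=2-\sum_{\rm lower}(k-2)\le2 .
\]
Thus the tree is a chain. Its two ends are planes of Maslov index $2$, and its other top components are cylinders of Maslov index $0$.

A component $u$ in $T^*L_i$ is therefore a cylinder, with ends in classes $\gamma$ and $-\gamma$. It cuts the chain into two halves, each of which compactifies to a disc of Maslov index $2$. By positivity of intersections, both halves miss $F_\infty$ and one of them misses $S_\infty$. That half lies in $P$, so $\mu(\gamma)=\pm2$. Since $\mu$ is even, $\gamma$ is primitive.

The function $\theta^\perp\circ u$ lifts to a real function $f$ on the cylinder, and $f$ has limits at both ends. Put $g=p^\perp\circ u$. The Cauchy--Riemann equation gives $dg=\rho\,df\circ j$, where $j$ is the complex structure of the domain. If $f$ is not constant, it attains a regular value different from the two limits. The corresponding level set contains a circle along which $dg$ never vanishes, which is impossible. So $f$ and $g$ are constant. Hence $u$ maps onto a straight cylinder, and its degree is one because $\gamma$ is primitive.
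\end{proof}

\begin{proof}[Proof of Proposition \ref{fibered}]
\head{Step 1: The fibers are almost straight near $L$.}
Pass to a subsequence of $N$ along which the fibers through one chosen point of each $L_i$ converge. Let $\pm\gamma_i$ be the class of the limiting cylinder through that point.

Consider any convergent sequence of fibers along a further subsequence. Its components in $T^*L_i$ also have class $\pm\gamma_i$. Indeed, straight cylinders of non-parallel classes intersect transversally. Such an intersection would persist for large $N$, which is impossible for the leaves of a foliation. Arguing by contradiction with (B) and Lemma \ref{limit}, we obtain:

\begin{itemize}
\item[$(*)$] For large $N$, the fiber of $\pi_N$ through any point $z\in\{|p|\le1\}\subset U_i$ contains an annulus through $z$ which is $C^1$-close to the part in $\{|p|\le2\}$ of the straight cylinder of class $\gamma_i$ through $z$. The error tends to zero uniformly in $z$.
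\end{itemize}

\head{Step 2: Straightening.}
We work in each $U_i$ separately. Change to linear coordinates $(\theta_1,\theta_2)\in S^1\times S^1$ in which $\gamma_i$ is the class of the $\theta_1$-circle, and let $p_1,p_2$ be the dual coordinates. The straight cylinders are then the level sets of $(\theta_2,\,p_2-\kappa p_1)$, for a constant $\kappa$. For small $\epsilon$, the regions
\[
B'=\{|p_1|,|p_2|\le\epsilon\}\subset B=\{|p_1|,|p_2|\le3\epsilon\}
\]
lie in $\{|p|\le1\}$. By $(*)$, the fibers in $B$ are locally graphs $(\theta_2,p_2)=(f,g)$ over the coordinates $(\theta_1,p_1)$. Here $dg$ is bounded independently of $N$, and $df\to0$ uniformly. On any such graph
\begin{equation}\label{graph}
\w=dp_1\wedge d\theta_1+dg\wedge df .
\end{equation}

The hypersurface $\{p_1=0\}$ cuts the fibers in curves that are graphs over $\theta_1$. For large $N$, those starting on the circle $c=\{\theta_1=0,\ p=0\}$ stay in the interior of $B'$ and close up after one turn, by $(*)$. They sweep out an embedded torus $L_i'$. Since $c$ lies in a surface transverse to the fibers, $\pi_N|_c$ is an immersion. So $L_i'$ is fibered by $\pi_N$, with circles parallel to $\gamma_i$.

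The slices $L_i'\cap\{\theta_1=\text{const}\}$ form a loop of embedded essential circles in the annulus $\{(\theta_2,p_2):|p_2|<\epsilon\}$. The space of such circles is contractible \cite{Gra}. Contract the loop to the circle $p_2=0$, apply isotopy extension with the parameter $\theta_1$, and cut the isotopy off in the variable $p_1$. This gives a diffeomorphism $\Psi$, supported in the interior of $B'$, which preserves $\theta_1$ and $p_1$ and maps $L_i'$ to $L_i$. The images of the fibers under $\Psi$ are still local graphs over $(\theta_1,p_1)$, but in $B'$ they need not be symplectic.

We repair this by squeezing the coordinate $p_2$. Choose functions $\zeta,k$ supported in $(-3\epsilon,3\epsilon)$, with $0\le\zeta\le1$ and $k'\le1$, such that $\zeta(t)=1$ and $k(t)=t$ for $|t|\le\epsilon$. For $0<\eta<1$ let $R_\eta$ be the diffeomorphism
\[
p_2\mapsto p_2-(1-\eta)\,\zeta(p_1)\,k(p_2)
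\]
which leaves the other coordinates unchanged. It is supported in $B$, fixes $L_i$, and has derivative bounded independently of $\eta$.

First fix $N$ so large that, by (\ref{graph}), $R_\eta$ keeps the fibers in $B\setminus B'$ symplectic for every $\eta$. This fixes $\Psi$. On $B'$ the map $R_\eta$ multiplies the last term of (\ref{graph}) by $\eta$. Hence for small $\eta$ the map $R_\eta\circ\Psi$ takes all fibers to symplectic surfaces. Doing this for every $i$ gives the required fibration $\pi=\pi_N\circ(R_\eta\circ\Psi)^{-1}$.
\end{proof}

\section{Normal form of a Lagrangian link}\label{normal}

\begin{prop}\label{peel}
After a Lagrangian isotopy, some component of any nonempty Lagrangian link bounds a standard solid torus disjoint from the other components.
\end{prop}

\begin{proof}
Let $L$ be fibered by $\pi$.

\head{Step 1: An innermost solid torus.}
Each circle $C$ of $L$ bounds a unique disc $D(C)$ in its fiber that misses $S_\infty$. For $C\subset L_i$, the area $a_i$ of $D(C)$ is independent of $C$, by Stokes' theorem and the Lagrangian condition.

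Choose $i$ with $a_i$ minimal, and let $C\subset L_i$. If another circle $C'$ of $L$ met $D(C)$, it would lie in the interior of $D(C)$, and $D(C')$ would have smaller area. So $D(C)\cap L=C$, and the discs $D(C)$, $C\subset L_i$, are pairwise disjoint. Their union is an embedded solid torus $V\subset P$ with $V\cap L=\partial V=L_i$.

\head{Step 2: Deforming the symplectic form.}
By Moser's theorem with parameters, we can identify $V$ with $S^1\times\{|w|\le r\}$ so that the slices are the discs $D(C)$ and $\w$ restricts to $\w_\C$ on each of them. Since $\w$ is closed,
\[
\w|_V=\w_\C+dH\wedge d\theta
\]
for some function $H$. As $L_i$ is Lagrangian, $H$ is constant on each boundary circle. We normalize it to vanish on $\partial V$.

Thicken the immersed curve $\pi(L_i)$ to an immersed annulus. The pull-back of $\pi$ to this annulus maps to $X$ by a local diffeomorphism, which is injective near the copy of $V$. So $\theta$ extends to a neighborhood $O$ of $V$ in such a way that $d\theta$ vanishes on the fibers. We may assume that $O\subset P$ and that $O$ misses the other components. Extend $H$ with compact support in $O$, and put $\alpha=H\,d\theta$. Then $d\alpha$ vanishes on $L$ and on the fibers.

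Let $\sigma\ge0$ be a $2$-form on the base which vanishes near $\infty$ and is positive on $\pi(\operatorname{supp}\alpha)$. For $m\ge0$ and $t\in[0,1]$,
\[
(\w+m\pi^*\sigma-t\,d\alpha)^2=(\w-t\,d\alpha)^2+2m\,\w\wedge\pi^*\sigma .
\]
As in Thurston's construction \cite{Th}, this is positive when $t=0$, and it is positive for all $t$ when $m$ is large. Increasing first $m$ and then $t$ gives a path of symplectic forms $\w_s$, $s\in[0,1]$, with $\w_0=\w$.

The map $\pi$ has rank one on $L$ and on $V$, so $\pi^*\sigma$ vanishes on both. Hence $L$ is Lagrangian for every $\w_s$, and $\w_1|_V=\w_\C$. All the tori $\{|w|=r'\}\subset V$ are therefore $\w_1$-Lagrangian. Move $L_i$ through them to one with $r'<r$. By the neighborhood theorem for hypersurfaces \cite{MS}, this torus bounds a standard solid torus for $\w_1$.

\head{Step 3: Returning to $\R^4$.}
Regard $X\setminus F_\infty$ as an open subset of $\C\times S^2$, and extend each $\w_s$ by the split form. The surface $S=\C\times\{\infty\}$ is symplectic for all $\w_s$.

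Choose a primitive of $\sigma$ on $\C$ which is a constant multiple of $d\arg z$ outside a compact set. Together with $\alpha$, it gives primitives $\nu_s$ of $d\w_s/ds$. By adding the differentials of compactly supported functions that vanish on $S$, we arrange that $\nu_s$ vanishes on the $\w_s$-orthogonal complement of $TS$. The Moser vector field is then tangent to $S$. It is complete, since outside a compact set it is radial and changes $|z|^2$ at a bounded rate.

Its flow $h_s$ preserves $S$ and satisfies $h_s^*\w_s=\w$. So $h_s^{-1}(L)$ is a Lagrangian isotopy in $(\C\times S^2)\setminus S\subset\R^4$. Follow it by the image under $h_1^{-1}$ of the isotopy of $L_i$ found in Step 2.
\end{proof}

\begin{theo}\label{nf}
Every oriented Lagrangian link is Lagrangian isotopic to a framed link.
\end{theo}

\begin{proof}
We use induction on the number of components. By Proposition \ref{peel} we may assume that $L=K\cup\partial V$, where $V$ is standard and disjoint from $K$. Give $V$ a tail. By induction, a Lagrangian isotopy takes $K$ to a framed link $K'$. Choose a standard solid torus $V'\subset\R^4\setminus K'$ with a tail, whose core represents the image of the core of $V$. Lemma \ref{extend} gives a Lagrangian isotopy from $L$ to the framed link $K'\cup\partial V'$.
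\end{proof}

\section{Bases of a marked group}\label{alg}

\begin{theo}\label{moves}
Any two bases of a marked group are related by a sequence of moves.
\end{theo}

When all the $\lambda_i$ are trivial, this is the known description of generators for the basis-conjugating automorphisms of a free group \cite{Hu,McC}. In general we use folds of group actions on trees \cite{St,BF}. The point is that every fold can be carried out by moves. We refer to \cite{Se} for Bass--Serre theory.

\head{Closed sets of indices.}
Let $(y_i,\lambda_i)_{i\in I}$ be a basis. For $E\subset I$ put $G_E=\langle y_i\mid i\in E\rangle$. Call $E$ \emph{closed} if $\lambda_i\in G_E$ for all $i\in E$.

\begin{lem}\label{closed}
Let $E$ be closed.
\begin{enumerate}
\item Moves (M2) can make $E$ an initial segment of the ordering.
\item There is a retraction $r_E:G\to G_E$ which kills $y_i$ for all $i\notin E$.
\item For $g\in G_E$, conjugating all pairs with $i\notin E$ by $g$ can be done by moves (M1) and (M2).
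\end{enumerate}
\end{lem}

\begin{proof}
Let $j\in E$. Applying the retraction onto $G_{<j}$ to $\lambda_j\in G_E$ shows that $\lambda_j$ is a word in the $y_k$ with $k\in E$ and $k<j$. So whenever $j$ immediately follows an index outside $E$, the two can be exchanged. This proves (i), and (ii) and (iii) follow from (i).
\end{proof}

\head{Diagrams.}
Fix a basis $(x_i,\nu_i)_{i\in I}$ of $G$, with last index $n$, and put $H=\langle x_i\mid i\ne n\rangle$. Let $T$ be the Bass--Serre tree of
\[
G=\langle H,x_n\mid[x_n,\nu_n]\rangle .
\]
The group $G$ preserves an orientation of $T$ and acts transitively on vertices and on edges. Vertex stabilizers are the conjugates of $H$. Edge stabilizers are the conjugates of $\langle\nu_n\rangle$, so they are cyclic.

Let $(y_i,\lambda_i)_{i\in I}$ be a second basis, with its own ordering. Its pairs are conjugate to those of the first. So for $i\ne n$, the elements $y_i$ and $\lambda_i$ fix a common vertex. The element $y_n$ translates a line, its \emph{axis}, by one edge in the positive direction. Every edge of the axis has stabilizer $\langle\lambda_n\rangle$.

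Let $I_0$ be an initial segment of the second basis. Moves (M1) and (M2) on the basis of $G_{I_0}$ are also moves on the basis of $G$, and they leave the other pairs alone. We will apply Lemma \ref{closed} inside $G_{I_0}$.

A \emph{diagram} for $I_0$ consists of:
\begin{itemize}
\item a finite tree $\Lambda$, each edge $e$ of which is oriented from a vertex $o(e)$ to a vertex $t(e)$ and carries a label $c_e\in G_{I_0}$;
\item a simplicial map $f:\Lambda\to T$ which takes edges to edges, not necessarily respecting orientations;
\item a map $v$ from $I_0$ to the vertices of $\Lambda$.
\end{itemize}
For a vertex $w$, let $H_w$ be the group generated by the $y_i$ with $v(i)=w$ and $i\ne n$, and by the labels $c_e$ with $t(e)=w$. We require:
\begin{itemize}
\item[(D1)] $\lambda_i\in H_{v(i)}$ for all $i\in I_0$, and $c_e\in H_{o(e)}$ for all edges $e$;
\item[(D2)] $H_w$ fixes $f(w)$ for all $w$;
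\item[(D3)] if $n\in I_0$, then $f(v(n))$ lies on the axis of $y_n$.
\end{itemize}
An edge with trivial label may be reversed at will.

An edge $e$ cuts $\Lambda$ into parts $\Lambda_e^-\ni o(e)$ and $\Lambda_e^+\ni t(e)$. Let $I_e^\pm=v^{-1}(\Lambda_e^\pm)$. Since $\Lambda$ has no oriented cycles, induction along oriented paths using (D1) shows that all the $H_w$ lie in $G_{I_0\setminus\{n\}}$, and that
\begin{equation}\label{sides}
H_w\subset G_{I_e^-}\ \text{ for }w\in\Lambda_e^-,\qquad
H_w\subset\langle c_e,\,G_{I_e^+}\rangle\ \text{ for }w\in\Lambda_e^+ .
\end{equation}
In particular $c_e\in G_{I_e^-}$, and the sets $I_e^-$ and $I_0\setminus\{n\}$ are closed. By Lemma \ref{closed}(iii), the following operations can therefore be done by moves. Both preserve (D1)--(D3).
\begin{itemize}
\item[(a)] For $g\in H_{o(e)}$, conjugate by $g$ the pairs indexed by $I_e^+$ and the labels on $e\cup\Lambda_e^+$. Replace $f$ by $gf$ on $e\cup\Lambda_e^+$.
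\item[(b)] For $g\in H_{v(n)}$, conjugate the single pair $(y_n,\lambda_n)$ by $g$.
\end{itemize}

We now define the \emph{directions} at a vertex $w$. Each direction $d$ has an edge $f(d)$ of $T$ at $f(w)$, and a group $C_d\subset H_w$ that fixes this edge. Every edge $e$ of $\Lambda$ at $w$ is a direction, with edge $f(e)$ and group $\langle c_e\rangle$. If $w=v(n)$, the two edges of the axis at $f(w)$ are also directions, with group $\langle\lambda_n\rangle$. The diagram is \emph{folded} if, at every $w$:
\begin{itemize}
\item[(F1)] the stabilizer of $f(d)$ in $H_w$ is $C_d$, for every direction $d$;
\item[(F2)] distinct directions have edges in distinct $H_w$-orbits.
\end{itemize}

\begin{lem}\label{fold}
If $I_0$ has a diagram, then after moves within $I_0$ it has a folded diagram.
\end{lem}

\begin{proof}
\head{Step 1: Achieving (F1) without adding edges.}
Condition (F1) always holds for the directions along the axis. Suppose it fails for an edge $e$ at $w$. The stabilizer of $f(e)$ in $H_w$ is then a cyclic group $\langle s\rangle$ which properly contains $\langle c_e\rangle$.

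We claim that we may assume $w=o(e)$. If $c_e=1$, reverse $e$ if necessary. Suppose that $c_e\ne1$ and $w=t(e)$. Then $c_e=s^k$ with $|k|\ge2$. By (\ref{sides}), the retraction $r_{I_e^-}$ fixes $c_e$ and sends $s$ to some power $c_e^j$. Hence $c_e=c_e^{jk}$, which is impossible in a torsion free group. This proves the claim.

Now replace the label $c_e$ by $s$. Conditions (D1)--(D3) persist. Each such step enlarges the group $\langle c_e\rangle$ inside the cyclic stabilizer of $f(e)$. So (F1) holds after finitely many steps.

\head{Step 2: Removing an edge when (F2) fails.}
Assume (F1), and suppose that $gf(d')=f(d)$ for directions $d\ne d'$ at $w$ and some $g\in H_w$. Then $gC_{d'}g^{-1}=C_d$. The directions $d,d'$ cannot both lie along the axis, because $g$ fixes $f(w)$ and preserves the orientation of $T$.

\head{Case 1: $d=e$ and $d'=e'$ are edges of $\Lambda$.}
If the labels are nontrivial, the two edges cannot both point into $w$. For then $I_{e'}^-\subset I_e^+$, so $r_{I_e^-}$ would kill $c_{e'}$ and fix $c_e$, contradicting $c_e^{\pm1}=gc_{e'}g^{-1}$. After exchanging the roles of the edges, or reversing a trivially labelled edge, we may thus assume $o(e')=w$.

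Apply operation (a) to $e'$ and $g$. Now $f(e')=f(e)$ and $\langle c_{e'}\rangle=\langle c_e\rangle$. Glue $e'$ to $e$, keeping the label and orientation of $e$. This merges their other endpoints $u$ and $u'$. Since $c_e\in H_u$, the group of the merged vertex is $\langle H_u,H_{u'}\rangle$. All other vertex groups are unchanged by the gluing. We obtain a diagram with one edge fewer.

\head{Case 2: $d=e$ is an edge of $\Lambda$ and $d'$ lies along the axis.}
Here $w=v(n)$. Apply operation (b) to $g$. Now $f(e)$ is an edge of the axis and $\langle c_e\rangle=\langle\lambda_n\rangle$. So there is $h\in\{y_n,y_n^{-1}\}$ with $hf(t(e))=f(o(e))$.

The set $I_e^-\cup\{n\}$ is closed, since $\lambda_n\in\langle c_e\rangle\subset G_{I_e^-}$. By Lemma \ref{closed}(iii) we may conjugate by $h$ all pairs indexed by $I_e^+\setminus\{n\}$. Conjugate the labels in $\Lambda_e^+$ by $h$ as well, and replace $f$ by $hf$ on $\Lambda_e^+$. As $h$ commutes with $c_e$ and $\lambda_n$ and preserves the axis, this conjugates the vertex groups of $\Lambda_e^+$ by $h$ and preserves (D1)--(D3) at every vertex.

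The two ends of $e$ now have the same image, and we collapse $e$. Since $c_e\in H_{o(e)}$, the merged vertex has group $\langle H_{o(e)},H_{t(e)}\rangle$. Again we obtain a diagram with one edge fewer.

\medskip
Alternating Steps 1 and 2 finitely many times gives a folded diagram.
\end{proof}

\begin{lem}\label{embed}
Suppose that $I_0$ has a folded diagram.
\begin{enumerate}
\item An element of $G_{I_0}$ which fixes a vertex of $T$ is conjugate in $G_{I_0}$ into some $H_w$.
\item If $I_0=I$, then $\Lambda$ is a single vertex $w$, and $H_w$ is the full stabilizer of $f(w)$.
\end{enumerate}
\end{lem}

\begin{proof}
Form the graph of groups on $\Lambda$ with vertex groups $H_w$ and edge groups $\langle c_e\rangle$. If $n\in I_0$, add a loop at $v(n)$ whose stable letter centralizes $\langle\lambda_n\rangle$. Let $\widetilde G$ be its fundamental group and $\widetilde T$ its Bass--Serre tree. The inclusions of the $H_w$, with the stable letter sent to $y_n$, define a surjection $\widetilde G\to G_{I_0}$. The map $f$ extends to an equivariant map $\widetilde T\to T$.

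The edges of $\widetilde T$ at $w$ are the cosets $hC_d$ with $h\in H_w$, and they map to the edges $hf(d)$. Conditions (F1) and (F2) thus say that $\widetilde T\to T$ is locally injective. Being a map of trees, it is injective. An element of the kernel of $\widetilde G\to G_{I_0}$ therefore fixes $\widetilde T$, so it lies in a vertex group and is trivial. Hence $\widetilde G=G_{I_0}$, and $\widetilde T$ is a $G_{I_0}$-invariant subtree of $T$.

An element of $G_{I_0}$ that fixes a vertex of $T$ also fixes the nearest vertex of $\widetilde T$. This proves (i). If $I_0=I$, then $\widetilde T=T$ and there is one orbit of vertices, because $G$ is transitive on the vertices of $T$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{moves}]
We use induction on $|I|$, and keep the notation above.

First we construct folded diagrams for longer and longer initial segments $I_0$. For $I_0=\emptyset$ take a point. Suppose $I_0$ has a folded diagram, and let $m$ be the next index. The element $\lambda_m\in G_{I_0}$ fixes a vertex of $T$. By Lemma \ref{embed}(i) and a move (M1), we may assume that $\lambda_m\in H_w$ for some $w$.

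Choose a vertex $z$ of $T$ fixed by $\lambda_m$, which is also fixed by $y_m$ if $m\ne n$, and which lies on the axis if $m=n$. Then $\lambda_m$ fixes the geodesic from $f(w)$ to $z$. Attach a copy of this geodesic to $\Lambda$ at $w$. Orient its edges away from $w$, label them $\lambda_m$, and let $v(m)$ be its endpoint. This is a diagram for $I_0\cup\{m\}$, and we fold it by Lemma \ref{fold}.

At the end $I_0=I$. By Lemma \ref{embed}(ii), the group $\langle y_i\mid i\ne n\rangle$ is the stabilizer of a vertex $z_0$ on the axis of $y_n$. After a move (M0), this stabilizer is $H$, and $z_0$ is the base vertex of $T$, which lies on the axis of $x_n$. The set $I\setminus\{n\}$ is closed, so we can make $n$ the last index.

Pairs in $H$ that are conjugate in $G$ are conjugate in $H$, because $H$ is a retract. So $(y_i,\lambda_i)_{i\ne n}$ and $(x_i,\nu_i)_{i\ne n}$ are bases of the same marked group $H$. By induction, moves make them equal. These moves extend to $G$. They change $(y_n,\lambda_n)$ only by conjugation in $H$, so its axis still passes through $z_0$.

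The outgoing edges at $z_0$ form a single $H$-orbit. After one more move (M1), the axes of $x_n$ and $y_n$ therefore share an edge $e_0$. Write $(y_n,\lambda_n)=g(x_n,\nu_n)g^{-1}$. Since $g$ maps the first axis to the second, $gx_n^k$ fixes $e_0$ for some $k$. Hence $g\in\langle x_n,\nu_n\rangle$. This group is abelian, so $(y_n,\lambda_n)=(x_n,\nu_n)$.
\end{proof}

\section{Isotopy classes and monodromy groups}\label{proofs}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
By Theorem \ref{nf}, the marked group of a Lagrangian link has a basis. Conversely, every basis has a model. This proves (i).

For (ii), we may assume by Theorem \ref{nf} that $L$ and $L'$ are framed, with bases $b$ and $b'$. Let $\psi:G(L)\to G(L')$ be an isomorphism of marked groups. Then $(L,\psi)$ is a model of the basis $\psi(b)$ of $G(L')$, and $(L',\mathrm{id})$ is a model of $b'$. These two bases are related by moves, by Theorem \ref{moves}. Proposition \ref{models} gives the required isotopy.
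\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{mono}}]
We may assume that $L$ is framed. Then $H_1(L_i)$ has the basis $\beta_i,\delta_i$, with $\iota_i(\beta_i)=1$ and $\iota_i(\delta_i)=\lambda_i$.

\head{Step 1: Self-isotopies preserving each oriented component.}
Consider a smooth self-isotopy of $L$ which preserves $\mu$, each component, and each orientation. Its monodromy fixes $\delta_i$ and sends $\beta_i$ to $\beta_i+k_i\delta_i$, for some integers $k_i$. It also preserves $\ker\iota_i$, so $\lambda_i^{k_i}=1$. Thus $k_i=0$ unless $\lambda_i=1$.

Conversely, suppose $\lambda_i=1$. We construct a Lagrangian self-isotopy with $k_i=1$ and $k_j=0$ for $j\ne i$, which acts on $G(L)$ by an inner automorphism. By (M2) and Proposition \ref{models}, we may assume that $L_i$ is the first component of the frame.

The torus $L_i$ alone is Lagrangian isotopic to a Clifford torus, by Theorem \ref{main}. Every automorphism of the first homology of a Clifford torus that preserves $\mu$ is a Lagrangian monodromy \cite[Theorem 1.1]{Y}. So $L_i$ has a Lagrangian self-isotopy with $k_i=1$. It preserves orientation, hence acts trivially on $G(L_i)\cong\Z$. Extend it over the other components by Lemma \ref{extend}. The extension induces the identity on $G(L)$ and fixes $\beta_j$ for $j\ne i$, as required.

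\head{Step 2: The general case.}
Orient $L'$ by means of $\phi_1$. Then $\phi_1$ induces an isomorphism of marked groups. By Theorem \ref{main}, an orientation preserving Lagrangian isotopy induces the same isomorphism up to an inner automorphism. It matches the components in the same way as $\phi_1$, because the meridians form a basis of the abelianization. The two isotopies thus differ by a self-isotopy as in Step 1. Composing with the Lagrangian self-isotopies constructed there makes the maps on $H_1$ agree. This proves the first assertion and the formula for $\cL(L)$.

Recording the action on oriented components defines a homomorphism $\cL(L)\to\Sigma(L)$. It is onto by Theorem \ref{main}, and its kernel is $\Z^{r(L)}$ by Step 1.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cons}}]
We use one smooth fact. Two embedded solid tori in $\R^4\setminus K$ with freely homotopic cores are isotopic there. Indeed, the cores are isotopic, and a thin solid torus is determined up to isotopy by an oriented plane field in the normal bundle of its core. Such a field is a map $S^1\to S^2$, so it is unique up to homotopy.

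(i) Necessity follows from Theorem \ref{nf}. For sufficiency, make the components Lagrangian one at a time. Carry each solid torus along by ambient isotopy, and replace it by a standard one using the fact above.

(ii) Fix an orientation of the smooth link. By Theorem \ref{nf}, $\lambda_i$ generates the image of $\iota_i$, which depends only on the smooth link. So the smooth link determines each $\lambda_i$ up to inversion. At least one $\lambda_i$ is trivial. There are thus at most $2^{n-1}$ markings, and Theorem \ref{main} applies.

(iii) A basis has $\lambda_1=1$ and $\lambda_2=x_1^k$. Reversing the orientation of $L_2$ changes the sign of $k$, so we may take $k\ge0$. The integer $k$ is a smooth invariant. It is the divisibility of the map $H_1(L_2)\to H_1(\R^4\setminus L_1)\cong\Z$, while the corresponding map for $L_1$ vanishes.

(iv) Let $L^\pm$ be models of
\[
\lambda_1=1,\qquad\lambda_2=x_1,\qquad\lambda_3=x_1x_2^{\pm1},
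\]
with the same first two components. Let $\ell_{ij}$ be the exponent sum of $x_j$ in $\lambda_i$. The pattern of nonzero entries determines the order of the components. Reversing the orientation of $L_i$ changes the signs of the $i$th row and the $i$th column. So the product $\ell_{21}\ell_{31}\ell_{32}$ is invariant under Lagrangian isotopy. It equals $\pm1$ for $L^\pm$.

On the other hand, take a neighborhood $S^1\times B^3$ of $V_2$ disjoint from $L_1$. Rotate $B^3$ through the angle $\pi$ about a diameter of the flat disc, and cut the rotation off near $\partial B^3$. This is the reflection of \cite[Section 5]{Y}. It is a smooth self-isotopy of $L_1\cup L_2$ which fixes $x_1$ and inverts $x_2$. It carries the core of the third component of $L^+$ to a loop homotopic to that of $L^-$. By the fact above, $L^+$ and $L^-$ are smoothly isotopic.

(v) Put $L$ in fibered position by Proposition \ref{fibered}. The discs $D(C)$ have positive area and Maslov index $\pm2$. By monotonicity, the areas $a_i$ are all equal. So Step 1 in the proof of Proposition \ref{peel} applies to every $i$, and it gives pairwise disjoint solid tori bounded by the $L_i$. The complement of these solid tori is simply connected. By (\ref{vk}), $G(L)$ is free on the meridians and all the $\lambda_i$ are trivial. This is also the marked group of a union of Clifford tori in disjoint balls, so Theorem \ref{main} finishes the proof.
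\end{proof}

\end{document}
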